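\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem*{conj*}{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\inter}{int}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\Ga}{\Gamma}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ceil}[1]{\lceil #1\rceil}
\numberwithin{equation}{section}

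\begin{document}

\title[The anomaly of convex bodies grows exponentially]
{The anomaly of convex bodies grows exponentially, even for translative packings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Davenport (1946) asked whether the upper bound in Minkowski's second theorem
can be multiplied by the lattice packing density of the body. The factor by
which this can fail is called the \emph{anomaly}, and Chabauty and Rogers (1949)
bounded it by $2^{(d-1)/2}$ in dimension $d$. We prove that an exponential
factor is necessary: there are symmetric convex polytopes of anomaly at least
$c^d$, for an absolute constant $c>1$. This remains true when the lattice
packing density is replaced by the translative one.

When few of the successive minima are short we also find the exact rate. If all
but the first $k$ minima are equal, where $k/\log d\to\infty$ and $k/d\to0$,
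then the largest possible anomaly is $(2-o(1))^k$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and statement of results}

\subsection{Davenport's problem}

Let $K\subseteq\RR^d$ be a $0$-symmetric convex body and $\La\subseteq\RR^d$ a
lattice. The \emph{successive minimum} $\la_i=\la_i(K,\La)$ is the least $t>0$
for which $tK$ contains $i$ linearly independent points of $\La$. Minkowski's
second theorem states that $\la_1\cdots\la_d\vol(K)\le 2^d\det\La$. For the
first minimum alone one has the better inequality
$\la_1^d\vol(K)\le\delta_L(K)\,2^d\det\La$, where $\delta_L(K)\le 1$ is the
density of a densest lattice packing of $K$. The following common strengthening
of the two goes back to Davenport~\cite{Davenport}.

\begin{conj*}[Davenport]
For every $0$-symmetric convex body $K$ and every lattice $\La$ in $\RR^d$,
\[
\la_1\cdots\la_d\,\vol(K)\le\delta_L(K)\,2^d\det\La .
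\]
\end{conj*}

Minkowski had proved this for $d=2$ and for ellipsoids, and Woods~\cite{Woods}
proved it for $d=3$. Its history is told in~\cite[\S18]{GL}, and the survey of
Aliev \& Henk lists it as open~\cite[Problem~3.2]{AlievHenk}.%
\footnote{A proof in all dimensions is claimed in the earlier
preprint~\cite{claim}. Theorem~\ref{thm:main} contradicts that claim.}

We study the quantitative form of the problem. Call a set $X\subseteq\RR^d$
\emph{$K$-admissible} if no difference of two distinct points of $X$ lies in
$\inter K$; that is, if $X+\frac12K$ is a packing. The \emph{critical
determinant} $\Delta(K)$ is the least determinant of a $K$-admissible lattice.
Similarly, let $1/\Delta_T(K)$ be the supremum of the upper densities
$\limsup_{R\to\infty}|X\cap[-R,R]^d|/(2R)^d$ of all $K$-admissible sets $X$.
The lattice and translative packing densities of $K$ are then
$\delta_L(K)=2^{-d}\vol(K)/\Delta(K)$ and
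$\delta_T(K)=2^{-d}\vol(K)/\Delta_T(K)$.

\begin{defn}
The \emph{anomaly} and the \emph{translative anomaly} of $(K,\La)$ are
\[
a(K,\La)=\frac{\la_1\cdots\la_d\,\Delta(K)}{\det\La},\qquad
a_T(K,\La)=\frac{\la_1\cdots\la_d\,\Delta_T(K)}{\det\La}.
\]
We write $A(d)$ for the supremum of $a(K,\La)$ over all $0$-symmetric convex
bodies and all lattices in $\RR^d$.
\end{defn}

Clearly $a_T\le a$, and the conjecture says that $A(d)=1$. The classical upper
bound is the following.

\begin{thm}[Chabauty~\cite{Chabauty}, Rogers~\cite{Rogers}]\label{thm:CR}
$A(d)\le 2^{(d-1)/2}$.
\end{thm}

Its proof makes no use of convexity, and for star bodies the constant is optimal,
as shown by Chabauty~\cite{Chabauty} and Mahler~\cite{Mahler}. The convex case
was taken up by Rankin~\cite{Rankin} and Woods~\cite{Woods}. We know of no
published lower bound for $A(d)$ that grows with $d$. Our first result says that
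convexity does not remove the exponential factor.

\begin{introthm}\label{thm:main}
There is an absolute constant $c>1$ such that, for all sufficiently large $d$,
there are a $0$-symmetric convex polytope $K$ and a lattice $\La$ in $\RR^d$ with
\[
\la_1\cdots\la_d\,\vol(K)\ \ge\ c^d\cdot\delta_T(K)\,2^d\det\La .
\]
In particular, $c^d\le A(d)\le 2^{(d-1)/2}$, so that $A(d)=2^{\Theta(d)}$.
\end{introthm}

Thus Davenport's inequality cannot be repaired by a subexponential correction,
not even if non-lattice packings are allowed on its right-hand side. The proof
gives $c=1+10^{-8}$, a value that we have not tried to optimize.

\subsection{Lattices with few short minima}

Let $A(d,k)$ be the supremum of $a(K,\La)$ over the pairs in $\RR^d$ with
$\la_{k+1}=\dots=\la_d=1$. For such a pair, the obvious way to get an admissible
lattice is to pass to a sublattice that omits the short vectors. This gives
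$A(d,k)\le 2^k$ and, if moreover $\la_1=\dots=\la_k=\la$, it gives
\begin{equation}\label{eq:upper}
a(K,\La)\le\bigl(\la\ceil{1/\la}\bigr)^k
\end{equation}
(see Proposition~\ref{prop:sublattice}). Davenport's conjecture predicts that
the rounding in \eqref{eq:upper} is unnecessary. We show that essentially all of
it is needed.

\begin{introthm}\label{thm:short}
Let $\la,\eps\in(0,1)$. There are $\kappa>0$ and $d_0$ with the following
property. For all $d\ge d_0$ and $1\le k\le\kappa d$, there are a $0$-symmetric
convex polytope $K$ and a lattice $\La$ in $\RR^d$ such that
$\la_1=\dots=\la_k=\la$, $\la_{k+1}=\dots=\la_d=1$, and
\[
a_T(K,\La)\ \ge\ d^{-10}\left(\frac{\la\ceil{1/\la}}{1+\eps}\right)^k .
\]
\end{introthm}

\begin{cor}\label{cor:sharp}\
\begin{enumerate}[(i)]
\item If $k/\log d\to\infty$ and $k/d\to0$, then $A(d,k)=(2-o(1))^k$. The same
holds with $a_T$ in place of $a$.
\item Let $0<\la<1$. Davenport's inequality holds in every dimension for all
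pairs whose successive minima lie in $\{\la,1\}$ if, and only if, $1/\la$ is an
integer.
\end{enumerate}
\end{cor}

\subsection{A restatement in terms of test sets}

To prove these results we must bound the density of \emph{all} packings of $K$.
The basic tool for this is the pigeonhole principle: if $C-C\subseteq\inter K$,
then $\Delta_T(K)\ge\vol(C)$. In this form it is useless here. Indeed,
$\vol(C)\le2^{-d}\vol(K)$ by the Brunn--Minkowski inequality, so Minkowski's
second theorem prevents such a $C$ from certifying an anomaly greater than one.
We use instead a test set $C$ only \emph{some} of whose differences lie in $K$.

\begin{introthm}\label{thm:test}
Let $\la,\eps\in(0,1)$. There are $\kappa>0$ and $d_0$ such that, for all
$d\ge d_0$ and $1\le k\le\kappa d$, there are a $0$-symmetric convex polytope
$K$, a lattice $\La$ and a bounded Borel set $C$ in $\RR^d$ for which:
\begin{enumerate}[(i)]
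\item $\la_1=\dots=\la_k=\la$ and $\la_{k+1}\ge1$;
\item $\vol(C)\ge\frac18\bigl(\ceil{1/\la}/(1+\eps)\bigr)^k\det\La$;
\item every $K$-admissible subset of $C$ has fewer than $d^9$ points.
\end{enumerate}
\end{introthm}

Our point of view resembles that of the finite checking theorem of Malikiosis, Santos
\& Schymura for the Lonely Runner Conjecture~\cite{MSS}. They project along a
vector attaining the first successive minimum, and exchange a small margin in the
quotient for control of the position in the fiber, which modulo the lattice is a
circle. We make a similar exchange with $k$ short vectors, although we use none of
their statements. The fiber is now a product of $k$ circular tracks, and $\La$
records the positions of $k$ runners at each ``time'' in the projected lattice.
Modulo $\ZZ$, an interval of length $1/\la$ covers a certain arc $\ceil{1/\la}$
times. A small margin in the quotient lets us put all $k$ runners in that arc,
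and this is the source of the factor $\ceil{1/\la}^k$ in (ii).

The body $K$ is the product of a cube and a doubled Voronoi cell, with a small
random ridge placed on each facet coming from the cell. The ridges avoid $\La$.
On the other hand, $n$ suitable points of $C$ produce on the order of $n^2$
differences, each of which falls inside $K$ for the right choice of its own ridge.
Up to the precision that matters, there are only $e^{O(dn)}$ such configurations
to check.

The other ingredients are adapted from known arguments: Blichfeldt's bound
for sphere packings~\cite{Blichfeldt}, the net argument for random polytopes of
Gluskin~\cite{Gluskin}, the treatment of independent sets in random Cayley graphs
by Alon \& Orlitsky~\cite{AlonOrlitsky}, and the greedy choice of a rainbow
clique in a properly edge-colored graph, as in Babai~\cite{Babai}.

Section~\ref{sec:prelim} collects standard facts. We construct $\La$ and $C$ in
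Section~\ref{sec:lonely}, and $K$ in Section~\ref{sec:ridges}, where
Theorem~\ref{thm:test} is proved. The remaining statements are derived from it in
Section~\ref{sec:end}.

\section{Preliminaries}\label{sec:prelim}

We write $|y|$ for the Euclidean norm, $B^m$ for the Euclidean unit ball of
$\RR^m$ and $\omega_m$ for its volume. We put $\TT^k=\RR^k/\ZZ^k$. For $x$ in
$\RR^k$ or in $\TT^k$, the symbol $\norm{x}$ denotes the largest distance from a
coordinate of $x$ to $\ZZ$, while $\norm{x}_\infty$ is the maximum norm on
$\RR^k$.

\subsection{Two ways of modifying a lattice}

The first one is the divisibility argument behind Theorem~\ref{thm:CR}.

\begin{prop}\label{prop:sublattice}
Suppose that $\la_{k+1}=\dots=\la_d=1$. Let $n_1,\dots,n_k$ be positive integers
with $n_i\la_i\ge1$, each a multiple of the next. Then
$a(K,\La)\le\prod_{i\le k}n_i\la_i$. In particular, $A(d,k)\le2^k$
and~\eqref{eq:upper} holds.
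\end{prop}

\begin{proof}
Put $n_i=1$ for $i>k$. Take linearly independent vectors attaining the minima,
and a basis $b_1,\dots,b_d$ of $\La$ spanning the same flag of subspaces. A
lattice vector whose last non-zero coordinate is the $i$-th one has $K$-norm at
least $\la_i$. If it lies in the sublattice generated by $n_1b_1,\dots,n_db_d$,
then it is $n_i$ times another such vector, so its $K$-norm is at least
$n_i\la_i\ge1$. This sublattice is therefore admissible, and
$\Delta(K)\le n_1\cdots n_k\det\La$. For the last two claims let $n_i$ be,
respectively, the least power of two not smaller than $1/\la_i$, and
$\ceil{1/\la}$.
\end{proof}

\begin{lemma}\label{lemma:push}
Suppose that $\la_k(K,\La)<1\le\la_{k+1}(K,\La)$. Then there is a lattice $\La'$
with $\det\La'\le\det\La$ that has the same first $k$ minima as $\La$ and all the
others equal to $1$.
\end{lemma}

\begin{proof}
If $K\cap\La$ spans $\RR^d$, take $\La'=\La$. Otherwise, choose a basis
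$b_1,\dots,b_d$ of $\La$ such that the hyperplane $H$ spanned by
$b_1,\dots,b_{d-1}$ contains $K\cap\La$. For $0<t\le1$ let $\La_t$ be generated
by $b_1,\dots,b_{d-1},tb_d$. The set of $t$ for which $\La_t$ meets
$K\setminus H$ is closed in $(0,1]$, contains all small $t$, and omits $1$. Let
$t_0$ be its maximum. By maximality, $\La_{t_0}$ has no point in
$(\inter K)\setminus H$. So $\La_{t_0}$ has the same points as $\La$ in
$\inter K$, it has smaller determinant, and its points in $K$ span a larger
subspace. Now repeat.
\end{proof}

\subsection{Averaging arguments}

\begin{lemma}\label{lemma:average}
Let $C\subseteq\RR^d$ be a bounded Borel set whose $K$-admissible subsets have
at most $M$ points. Then $\Delta_T(K)\ge\vol(C)/M$.
\end{lemma}

\begin{proof}
Say $C\subseteq[-r,r]^d$, and let $X$ be admissible. We have $|X\cap(t+C)|\le M$
for every $t$. Integration over $t\in[-R-r,R+r]^d$ gives
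$|X\cap[-R,R]^d|\vol(C)\le M(2R+2r)^d$.
\end{proof}

\begin{lemma}[Blichfeldt]\label{lemma:Blichfeldt}
Among any $j\ge2$ points of $\rho B^m$ there are two at squared distance at most
$2\rho^2j/(j-1)$.
\end{lemma}

\begin{proof}
$\sum_{a<b}|y_a-y_b|^2=j\sum_a|y_a|^2-|\sum_ay_a|^2\le j^2\rho^2$.
\end{proof}

The only result that the proof of Theorem~\ref{thm:test} quotes is Siegel's mean
value theorem.

\begin{thm}[Siegel~\cite{Siegel}]\label{thm:Siegel}
Let $m\ge2$ and $V>0$. There is a probability measure on the lattices
$\Ga\subseteq\RR^m$ of determinant $V$ such that, for every bounded Jordan
measurable set $E\subseteq\RR^m$, the expected number of non-zero points of $\Ga$
in $E$ equals $\vol(E)/V$.
\end{thm}

\section{Projection along the short vectors, and the set of lonely points}
\label{sec:lonely}

\subsection{The lattice and the test set}

Fix $\la,\eps\in(0,1)$. Write
\[
\frac1\la=N-1+w,\qquad\text{where }N=\ceil{1/\la}\ge2\text{ and }0<w\le1,
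\]
and define the constants
\begin{equation}\label{eq:constants}
\alpha=10^{-3},\quad \theta=\frac{\eps w}2,\quad s=\frac{\alpha}{2N},\quad
\eta=\frac{s\theta}8,\quad \kappa=\frac{\log(1+\eta)}{4\log(2/w)}.
\end{equation}
Note that $\eta<10^{-4}$ and $\kappa<\frac12$. From now on $d$ is large in terms
of $\la$ and $\eps$, $1\le k\le\kappa d$, and $m=d-k\ge d/2$. We define $\rho>0$
by
\begin{equation}\label{eq:rho}
\rho^m(w+2\theta)^k=\tfrac14 .
\end{equation}
The choice of $\kappa$ ensures that
\begin{equation}\label{eq:margin}
\rho^2\le w^{-2k/m}\le(2/w)^{4\kappa}=1+\eta .
\end{equation}

Points of $\RR^d$ are written as $(x,y)\in\RR^k\times\RR^m$. A lattice
$\Ga\subseteq\RR^m$ of determinant $\omega_m$ and a homomorphism
$\sigma=(\sigma_1,\dots,\sigma_k):\Ga\to\TT^k$ define the lattice
\begin{equation}\label{eq:lattice}
\La=\{(x,u):u\in\Ga,\ x\equiv\sigma(u)\bmod\ZZ^k\},\qquad\det\La=\omega_m .
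\end{equation}
It contains $\ZZ^k\times\{0\}$, and its projection along this sublattice is
$\Ga$. We think of $\sigma_i(u)$ as the position of the $i$-th runner at time
$u$. Let
\[
Z=\{0,\dots,N-1\}^k+[0,w)^k\ \subseteq\ [0,1/\la)^k,
\]
a set of volume $(Nw)^k$, and let $J\subseteq\TT^k$ be the image of
$[-\theta,w+\theta]^k$.

\begin{defn}\label{defn:lonely}
A point $(x,y)\in Z\times\rho B^m$ is \emph{lonely} if the following hold for
every $u\in\Ga\setminus\{0\}$:
\begin{enumerate}[label=(L\arabic*)]
\item if $|u|^2\le1.9$, then $2\ip yu<|u|^2-\alpha$;
\item $|y-u|^2>1-\eta$;
\item if $x-\sigma(u)\in J$, then $|y-u|>\rho$.
\end{enumerate}
We denote by $C$ the (bounded, Borel) set of lonely points.
\end{defn}

\begin{prop}\label{prop:volume}
One can choose $\Ga$ and $\sigma$ so that $|u|>0.99$ for all
$u\in\Ga\setminus\{0\}$, and
\[
\vol(C)\ge\frac18\left(\frac N{1+\eps}\right)^k\det\La .
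\]
\end{prop}

\begin{proof}
Choose $\Ga$ at random as in Theorem~\ref{thm:Siegel}, with $V=\omega_m$. Then
give $\sigma$ independent uniform values on a basis of $\Ga$, so that $\sigma(u)$
is uniform in $\TT^k$ for each $u\ne0$. The expected number of non-zero points of
$\Ga$ in any ball of radius $r$ is $r^m$. In particular, the condition on the
lengths fails with probability at most $0.99^m$.

Fix $(x,y)\in Z\times\rho B^m$. If $u$ violates (L1), then $|u|^2\le1.9$ and
$|u-y|^2\le|y|^2+\alpha$. By \eqref{eq:margin},
\begin{align*}
|u-0.95y|^2&=0.95|u-y|^2+0.05|u|^2-0.0475|y|^2\\
&\le0.9025(1+\eta)+0.95\alpha+0.095<0.999 .
\end{align*}
So (L1) fails with probability at most $0.999^{m/2}$. Condition (L2) fails with
probability at most $(1-\eta)^{m/2}$. Finally, $J$ has measure at most
$(w+2\theta)^k$. Averaging first over $\sigma$ and then over $\Ga$, we see
from~\eqref{eq:rho} that (L3) fails with probability at most $\frac14$.

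For large $d$ these four probabilities add up to at most $\frac12$. By Fubini's
theorem, some pair $(\Ga,\sigma)$ satisfies the condition on the lengths and has
\[
\vol(C)\ge\frac12(Nw)^k\rho^m\omega_m
=\frac18\left(\frac{Nw}{w+2\theta}\right)^k\omega_m .
\]
Since $w+2\theta=(1+\eps)w$, this is the claimed bound.
\end{proof}

We fix such $\Ga$ and $\sigma$, and with them $\La$ and $C$.

\subsection{Differences of lonely points}

Twice the Voronoi cell of $\Ga$ is defined by the inequalities
$\ip zu\le|u|^2$, for $u\in\Ga\setminus\{0\}$. A difference of lonely points may
violate one of them, but only for a long $u$, only slightly, and only away from
the points of $\La$ above $u$.

\begin{lemma}\label{lemma:differences}
Let $(x,y),(x',y')\in C$, let $z=y-y'$, and let $u\in\Ga\setminus\{0\}$.
\begin{enumerate}[(i)]
\item If $\ip zu\ge|u|^2-\alpha$, then $|z-u|^2<|z|^2-1.898$.
\item $\ip zu<|u|^2+2\eta$.
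\item If $\norm{x-x'-\sigma(u)}\le\theta$, then $\ip zu<|u|^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i): One of $2\ip yu$ and $2\ip{y'}{-u}$ is at least $|u|^2-\alpha$. So
$|u|^2>1.9$ by (L1), and
\[
|z-u|^2=|z|^2-2\ip zu+|u|^2\le|z|^2-|u|^2+2\alpha<|z|^2-1.898 .
\]
For the other two parts we use the identity
\begin{equation}\label{eq:identity}
2\bigl(\ip zu-|u|^2\bigr)
=\bigl(|y|^2-|y-u|^2\bigr)+\bigl(|y'|^2-|y'+u|^2\bigr).
\end{equation}
(ii): By \eqref{eq:margin} and (L2), each bracket on the right is less than
$2\eta$.

\noindent(iii): Modulo $\ZZ^k$, both $x$ and $x'$ lie in $[0,w)^k$. The point
$x-\sigma(u)$ is within $\theta$ of $x'$, and $x'-\sigma(-u)$ is within $\theta$
of $x$, so both belong to $J$. By (L3), $|y-u|>\rho\ge|y|$ and
$|y'+u|>\rho\ge|y'|$. Hence both brackets on the right of~\eqref{eq:identity} are
negative.
\end{proof}

\section{Random ridges, and a finite checking result for packings}
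\label{sec:ridges}

\subsection{The body}

\begin{defn}
Let $u\in\Ga\setminus\{0\}$. A \emph{ridge at $u$} is either the zero function on
$\RR^k$ or a function
\[
h(x)=s\bigl(\tfrac12-|x_i-t|\bigr),
\]
where $1\le i\le k$, $t\equiv\sigma_i(u)+\frac12\bmod\ZZ$ and
$|t|\le N+\frac12$.
\end{defn}

There are at most $1+k(2N+2)\le4Nk$ ridges at $u$. The substitution
$x\mapsto-x$ maps them bijectively to the ridges at $-u$.

\begin{lemma}\label{lemma:ridges}
Every ridge $h$ at $u$ is concave and $s$-Lipschitz for $\norm{\cdot}_\infty$.
Moreover, for each $x\in[-N,N]^k$:
\begin{enumerate}[(i)]
\item $|h(x)|\le\alpha$;
\item if $(x,u)\in\La$, then $h(x)\le0$;
\item some ridge at $u$ takes the value $s\norm{x-\sigma(u)}$ at $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first assertion is clear. Part (i) follows from $|x_i-t|\le2N+\frac12$ and
$2Ns=\alpha$. In (ii) we have $x_i-t\in\frac12+\ZZ$. For (iii), take a coordinate
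$i$ at which $\norm{x-\sigma(u)}$ is attained, and let $t$ be a point of
$\sigma_i(u)+\frac12+\ZZ$ nearest to $x_i$.
\end{proof}

A \emph{system of ridges} is a choice of a ridge $h_u$ at each
$u\in\Ga\setminus\{0\}$, with $h_{-u}(x)=h_u(-x)$. It defines the set
\begin{equation}\label{eq:body}
K=\bigl\{(x,y):\norm x_\infty\le1/\la,\ \
\ip yu\le|u|^2+h_u(x)\text{ for all }u\in\Ga\setminus\{0\}\bigr\}.
\end{equation}

\begin{prop}\label{prop:minima}
For every system of ridges, $K$ is a $0$-symmetric convex polytope, and a point
that satisfies all inequalities in~\eqref{eq:body} strictly lies in $\inter K$.
The minima of $K$ with respect to $\La$ satisfy $\la_1=\dots=\la_k=\la$ and
$\la_{k+1}\ge1$.
\end{prop}

\begin{proof}
The set $K$ is symmetric by construction, and convex because ridges are concave.
The inequalities for a basis of $\Ga$ and its negative show that $K$ is bounded.
By Lemma~\ref{lemma:ridges}(i), on any bounded part of $[-N,N]^k\times\RR^m$ all
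but finitely many of the inequalities hold automatically. Since ridges are
piecewise linear, the first sentence follows.

As $|u|^2>\alpha$ for all $u\neq 0$, the origin is interior to $K$, and $K$ meets
$\RR^k\times\{0\}$ in the full cube $[-1/\la,1/\la]^k$. So a point $(x,0)$ with
$x\in\ZZ^k$ has $K$-norm $\la\norm x_\infty$. If $(x,u)\in K\cap\La$ and
$u\ne0$, then $h_u(x)\le0$, so $(x,ru)\notin K$ for every $r>1$. Thus no point of
$\La$ outside $\RR^k\times\{0\}$ is interior to $K$.
\end{proof}

\subsection{Reduction to finitely many configurations}

Partition $C$ into non-empty \emph{cells}, in such a way that two points $(x,y)$
and $(x',y')$ of the same cell satisfy
\[
\norm{x-x'}_\infty\le\theta/8\qquad\text{and}\qquad|y-y'|\le0.01 .
\]
The cube $[0,N]^k$ is covered by $\ceil{8N/\theta}^k$ cubes of side $\theta/8$.
By the usual volume argument, $\rho B^m\subseteq2B^m$ is covered by $801^m$ balls
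of radius $0.005$. So we need at most $Q^d$ cells, where $Q$ depends only on
$\la$ and $\eps$. The cells, and all the notions in the next definition, are
independent of the system of ridges.

\begin{defn}
An ordered pair of cells $(D,D')$ is \emph{close} if $|z|^2\le2.1$ for every
$(\xi,z)\in D-D'$. A vector $u\in\Ga\setminus\{0\}$ is a \emph{label} of a close
pair if $\ip zu\ge|u|^2-\alpha$ for some $(\xi,z)\in D-D'$. A pair is
\emph{labelled} if it is close and has a label.
\end{defn}

\begin{lemma}\label{lemma:label}
Let $(D,D')$ be a labelled pair.
\begin{enumerate}[(i)]
\item It has a unique label $u$, and $|z-u|<0.47$ for all $(\xi,z)\in D-D'$.
\item There is a ridge $h_{D,D'}$ at $u$ such that $D-D'\subseteq\inter K$ for
every system of ridges with $h_u=h_{D,D'}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i): If $u$ is a label, Lemma~\ref{lemma:differences}(i) gives a point of $D-D'$
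with $|z-u|^2<0.202$, so $|z-u|<0.45$. Hence $|z-u|<0.47$ on all of $D-D'$. Two
labels are therefore at distance less than $0.94$, and they coincide by
Proposition~\ref{prop:volume}.

(ii): Every $(\xi,z)\in D-D'$ has $\norm\xi_\infty<1/\la$, because
$Z\subseteq[0,1/\la)^k$. A non-zero $v\in\Ga$ other than $u$ is not a label, so
\[
\ip zv<|v|^2-\alpha\le|v|^2+h_v(\xi),
\]
whichever ridge $h_v$ is. It remains to find one ridge $h$ at $u$ such that
$\ip zu<|u|^2+h(\xi)$ on all of $D-D'$. Fix a point $(\xi_0,z_0)\in D-D'$. Every
other point of this set has $\norm{\xi-\xi_0}_\infty\le\theta/4$. There are two
cases:
\begin{itemize}
\item If $\norm{\xi_0-\sigma(u)}<\theta/2$, then $\norm{\xi-\sigma(u)}\le\theta$
on $D-D'$. The zero ridge works, by Lemma~\ref{lemma:differences}(iii).
\item Otherwise, Lemma~\ref{lemma:ridges}(iii) gives a ridge with
$h(\xi_0)\ge s\theta/2$. Then $h(\xi)\ge s\theta/4=2\eta$ on $D-D'$, and this
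ridge works by Lemma~\ref{lemma:differences}(ii).\qedhere
\end{itemize}
\end{proof}

We fix one ridge $h_{D,D'}$ for each labelled pair, and put $n=d^3$.

\begin{defn}
A sequence $(D_1,\dots,D_n)$ of cells is \emph{rich} if, among the pairs
$(D_a,D_b)$ with $a<b$, there are at least $n^2/40000$ labelled ones no two of
which have equal or opposite labels. A system of ridges \emph{blocks} the sequence
if, for some $a<b$, the pair $(D_a,D_b)$ has a label $u$ and $h_u=h_{D_a,D_b}$.
\end{defn}

\begin{prop}\label{prop:finite}
If a system of ridges blocks every rich sequence, then every $K$-admissible
subset of $C$ has fewer than $n^3$ points.
\end{prop}

\begin{proof}
Suppose that $S\subseteq C$ is admissible and has $n^3$ points. We write
$p=(x_p,y_p)$ for its points, and apply the words ``close'' and ``label'' to a
pair of points by way of the cells containing them.

Let $p,q\in S$ be distinct. Then $p-q\notin\inter K$, while
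$\norm{x_p-x_q}_\infty<1/\la$. So some $u\in\Ga\setminus\{0\}$ satisfies
\[
\ip{y_p-y_q}u\ge|u|^2+h_u(x_p-x_q)\ge|u|^2-\alpha .
\]
This has two consequences. First, every close pair of distinct points of $S$ is
labelled. Second, $|y_p-y_q|^2>1.898$ by Lemma~\ref{lemma:differences}(i). Now, if
$(p,q)$ and $(p,q')$ have the same label, then $|y_q-y_{q'}|<0.94$ by
Lemma~\ref{lemma:label}(i), and so $q=q'$. The same applies to the first entry.
That is:
\begin{equation}\label{eq:proper}
\text{a labelled pair in $S$ is determined by its label and either entry.}
\end{equation}

We choose distinct points $p_1,\dots,p_n\in S$, one at a time, so that the close
pairs $(p_a,p_b)$ with $a<b$ have distinct labels. Suppose that $p_1,\dots,p_j$
have been chosen, with $j<n$. They use at most $\binom j2$ labels. By
\eqref{eq:proper}, there are at most $j\binom j2$ points $q$ for which some
$(p_a,q)$ repeats one of these. Since $j+j\binom j2<n^3$, there is a new point
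$p_{j+1}$ for which this does not happen. The labels of the new close pairs
$(p_a,p_{j+1})$ also differ from one another, again by~\eqref{eq:proper}.

By Lemma~\ref{lemma:Blichfeldt} and~\eqref{eq:margin}, among any $100$ of the
chosen points there are two with $|y_p-y_q|<1.422$. Their cells are close, since
$(1.422+0.02)^2<2.1$. Double counting shows that at least
$\binom n2/\binom{100}2$ of the pairs $a<b$ are close. Discarding at most half of
them to avoid opposite labels, we keep at least $\binom n2/9900\ge n^2/40000$.

Thus the cells of $p_1,\dots,p_n$ form a rich sequence. As it is blocked,
Lemma~\ref{lemma:label}(ii) gives $p_a-p_b\in\inter K$ for some $a<b$, a
contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:test}}

Part (ii) is Proposition~\ref{prop:volume}, and part (i) holds for every system
of ridges by Proposition~\ref{prop:minima}. Since $n^3=d^9$,
Proposition~\ref{prop:finite} reduces part (iii) to the following statement.

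\begin{lemma}
For large $d$, some system of ridges blocks every rich sequence.
\end{lemma}

\begin{proof}
Choose $h_u$ uniformly among the ridges at $u$, independently for different pairs
$\{u,-u\}$, and let $h_{-u}(x)=h_u(-x)$. Only the finitely many labels of pairs
of cells are relevant. For a pair $(D,D')$ with label $u$, the event
$h_u=h_{D,D'}$ has probability at least $1/(4Nk)\ge1/(4Nd)$. A rich sequence
provides at least $n^2/40000$ independent events of this kind, and any one of
them blocks it. There are at most $Q^{dn}$ sequences. Hence the probability that
some rich sequence is not blocked is at most
\[
Q^{dn}\exp\left(-\frac{n^2}{160000\,Nd}\right)
=\exp\left(d^4\log Q-\frac{d^5}{160000\,N}\right),
\]
which is less than $1$ for large $d$.
\end{proof}

\section{Lower bounds for the anomaly}\label{sec:end}

\begin{proof}[Proof of Theorem~\ref{thm:short}]
Take $K$, $\La$ and $C$ from Theorem~\ref{thm:test}. For $d\ge8$,
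Lemma~\ref{lemma:average} gives
\[
\Delta_T(K)\ge\frac{\vol(C)}{d^9}
\ge d^{-10}\left(\frac{\ceil{1/\la}}{1+\eps}\right)^k\det\La .
\]
Replace $\La$ by the lattice of Lemma~\ref{lemma:push}. The inequality remains
true, the minima are now the required ones, and their product is $\la^k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Theorem~\ref{thm:short} with $\la=\frac23$, $\eps=\frac19$ and
$k=\lfloor\kappa d\rfloor$. Then $\la\ceil{1/\la}/(1+\eps)=\frac65$. In
\eqref{eq:constants} we have $N=2$, $w=\frac12$ and $\eta=1/1152000$, so that
$\kappa>1.5\cdot10^{-7}$ and $\kappa\log\frac65>2\cdot10^{-8}$. Therefore
\[
a_T(K,\La)\ge d^{-10}\left(\tfrac65\right)^{\kappa d-1}\ge(1+10^{-8})^d
\]
for large $d$. This is the inequality in the statement. The bounds for $A(d)$
follow from $a\ge a_T$ and Theorem~\ref{thm:CR}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sharp}]
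(i): The upper bound is Proposition~\ref{prop:sublattice}. Fix
$\la\in(\frac12,1)$ and $\eps\in(0,1)$. Since $k/d\to0$, Theorem~\ref{thm:short}
applies for large $d$, and it gives pairs with
$a_T^{1/k}\ge d^{-10/k}\cdot2\la/(1+\eps)$. Here $d^{-10/k}\to1$, because
$k/\log d\to\infty$. Now let $\la\to1$ and $\eps\to0$.

(ii): If $1/\la$ is an integer, use~\eqref{eq:upper}; the case where all minima
are equal is trivial. Otherwise choose $\eps$ with $\la\ceil{1/\la}>1+\eps$, and
apply Theorem~\ref{thm:short} with $k=\lfloor\kappa d\rfloor$ and $d$ large.
\end{proof}

\begin{rem}
If $K\subseteq K'\subseteq(1+\frac1d)K$, then $a_T(K',\La)\ge a_T(K,\La)/e$. So
Theorem~\ref{thm:main} also holds with smooth, strictly convex bodies in place of
polytopes.
\end{rem}

\begin{rem}
We have not determined the base of the exponential in $A(d)=2^{\Theta(d)}$. The
argument needs the margin $\eta$ in~\eqref{eq:margin} to be small, and this
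confines $k$ to a small fraction of $d$. At the other end, the factor $d^{-10}$
makes Theorem~\ref{thm:short} uninformative for bounded $k$. We do not know
whether $A(d)^{1/d}\to\sqrt2$, nor whether $\sup_dA(d,k)=2^k$ for each fixed $k$.
\end{rem}

\begin{thebibliography}{99}

\bibitem{AlievHenk}
I.~Aliev and M.~Henk, \emph{Minkowski's successive minima in convex and discrete
geometry}, Commun. Math. \textbf{31} (2023), no.~2, 35--59.

\bibitem{AlonOrlitsky}
N.~Alon and A.~Orlitsky, \emph{Repeated communication and Ramsey graphs}, IEEE
Trans. Inform. Theory \textbf{41} (1995), 1276--1289.

\bibitem{Babai}
L.~Babai, \emph{An anti-Ramsey theorem}, Graphs Combin. \textbf{1} (1985), 23--28.

\bibitem{Blichfeldt}
H.~F. Blichfeldt, \emph{The minimum value of quadratic forms, and the closest
packing of spheres}, Math. Ann. \textbf{101} (1929), 605--608.

\bibitem{Chabauty}
C.~Chabauty, \emph{Sur les minima arithm\'etiques des formes}, Ann. Sci. \'Ecole
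Norm. Sup. (3) \textbf{66} (1949), 367--394.

\bibitem{Davenport}
H.~Davenport, \emph{The product of $n$ homogeneous linear forms}, Proc. Kon. Ned.
Akad. Wet. \textbf{49} (1946), 822--828.

\bibitem{Gluskin}
E.~D. Gluskin, \emph{Diameter of the Minkowski compactum is approximately equal
to $n$}, Funct. Anal. Appl. \textbf{15} (1981), 57--58.

\bibitem{GL}
P.~M. Gruber and C.~G. Lekkerkerker, \emph{Geometry of Numbers}, 2nd ed.,
North-Holland, Amsterdam, 1987.

\bibitem{Mahler}
K.~Mahler, \emph{On the minimum determinant of a special point set}, Proc. Kon.
Ned. Akad. Wet. \textbf{52} (1949), 633--642.

\bibitem{MSS}
R.~D. Malikiosis, F.~Santos and M.~Schymura, \emph{Linearly exponential checking
is enough for the lonely runner conjecture and some of its variants}, Forum Math.
Sigma \textbf{13} (2025), e164; arXiv:2411.06903.

\bibitem{Rankin}
R.~A. Rankin, \emph{The anomaly of convex bodies}, Proc. Cambridge Philos. Soc.
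\textbf{49} (1953), 54--58.

\bibitem{Rogers}
C.~A. Rogers, \emph{The product of the minima and the determinant of a set},
Proc. Kon. Ned. Akad. Wet. \textbf{52} (1949), 256--263.

\bibitem{Siegel}
C.~L. Siegel, \emph{A mean value theorem in geometry of numbers}, Ann. of Math.
(2) \textbf{46} (1945), 340--347.

\bibitem{Woods}
A.~C. Woods, \emph{The anomaly of convex bodies}, Proc. Cambridge Philos. Soc.
\textbf{52} (1956), 406--423.

\bibitem{claim}
\emph{A short proof of Minkowski's second theorem and its application to some
open questions}, preprint (2016), arXiv:1609.08603.

\end{thebibliography}

\end{document}
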